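\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{note}[lemma]{Note}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\1}{\mathbf 1}
\newcommand{\W}{\mathcal W}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Kissing Numbers\\ and\\ Vertex Operator Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
The dimension of the Griess algebra of a vertex operator algebra of rank $c\le24$ is bounded explicitly in terms of $c$, under the sole assumption that the invariant form is positive-definite. The bound is attained in the ranks $8$, $16$, $47/2$ and $24$, where the maxima are $156$, $2296$, $96256$ and $196884$. As an application, the moonshine module is characterized as the only unitary vertex operator algebra of rank at most $24$ with an action of the Monster that is nontrivial in degree $2$.
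\end{abstract}

\section*{Introduction}

The kissing number of $\RR^n$ is the largest number of nonoverlapping unit balls that can touch a given one. Odlyzko and Sloane \cite{OS} and Levenshtein \cite{Le} proved that it is $240$ for $n=8$ and $196560$ for $n=24$. These values come from the $E_8$ lattice and the Leech lattice. The proof of optimality, however, uses no modular forms. It rests on positive-definiteness alone (cf.\ \cite{DGS}).

\vskip2ex

In the familiar analogy between lattices and vertex operator algebras (VOAs), an even lattice without roots corresponds to a VOA
\[
V=\CC\1\oplus V_2\oplus V_3\oplus\cdots
\]
with a positive-definite invariant form. The rank of the lattice corresponds to the central charge $c$, which is also called the rank of $V$. The vectors of norm $4$ correspond to the Griess algebra $B=V_2$. Let us therefore call the supremum $K(c)$ of $\dim B$, taken over all such VOAs of rank $c$, the {\it kissing number}\/ in rank $c$. The moonshine module $V^\natural$ of \cite{FLM} shows that $K(24)\ge196884$, and the question is whether it is optimal, as the Leech lattice is.

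Earlier results on $\dim B$ require one of two additional hypotheses. The first is modular invariance. It gives $\dim B=196884$ for holomorphic VOAs of rank $24$ (\cite{Zh}). For modular invariant conformal field theories with a suitable gap, it gives the estimates of Hellerman and Schmidt-Colinet \cite{HS}, and also the numerical bounds of Bae, Lee and Song \cite{BLS}, who found them saturated by the Monster and Baby Monster theories. The second is a large symmetry. The formula
\begin{equation}
\dim B=\frac{c\,(70c^2+955c+2388)}{2\,(c^2-55c+748)}
\tag{$*$}
\end{equation}
was found by Matsuo \cite{Ma1} in his study of VOAs of class $\mathcal S^6$, and was derived from design conditions by H\"ohn \cite{Ho2} and Tuite \cite{Tu}. A general VOA satisfies neither hypothesis, and the author has found no upper bound for $K(24)$ in the literature.

\vskip2ex

The aim of this paper is to solve the kissing number problem in the ranks $8$, $16$, $47/2$ and $24$.

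\vskip2ex

We will show that the right-hand side of $(*)$ is an upper bound for $\dim B$ whenever $c\le24$. Consequently
\[
K(8)=156,\quad K(16)=2296,\quad K(47/2)=96256,\quad K(24)=196884
\]
(Theorem \ref{main}). The VOA need not be rational or finitely generated, and need not have any nontrivial automorphism. We deduce that a unitary VOA of rank at most $24$ on which the Monster acts, nontrivially in degree $2$, is isomorphic to $V^\natural$ (Theorem \ref{monster}). For this statement even the condition $V_1=0$ is unnecessary.

Our reliance on positivity is suggested by Matsuo's classification \cite{Ma2} of the $3$-transposition groups realized by VOAs. He uses the positivity of the form in two ways. It allows $V$ to be decomposed into unitary modules over a Virasoro algebra, and it restricts the eigenvalues of the Gram matrix of a natural spanning family. His family consists of idempotents of central charge $1/2$, which our VOA may not have. We work with the zero modes of the primary vectors of degree $0$, $2$, $4$ and $6$, acting on the orthogonal complement of the conformal vector in $B$. The Virasoro decomposition shows that, after a rescaling which depends only on $c$, their Gram matrix has no eigenvalues other than $0$ and $1$. The diagonal entry belonging to the vacuum then gives the bound.

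\vskip2ex

The same argument turns Norton's quadratic trace formula into an inequality, and it applies to superalgebras. We do not prove that the optimal VOAs are unique. In rank $24$ this would include the unitary case of the uniqueness conjecture of \cite{FLM}.

\section{Casimir Vectors}

In this section we attach a sequence of vectors to each symmetric operator on a space of primary vectors of degree $2$, and find a linear relation among their squared norms.

\subsection{Positive-definite VOAs}

Except in Sect.\ \ref{super}, every VOA is subject to the following condition, which amounts to unitarity in the sense of \cite{DL}.
\begin{description}
\item{(I)}
$V=\bigoplus_{n\ge0}V_n$ with $V_0=\CC\1$ and $\omega\ne0$, and $V$ has a real form containing $\1$ and $\omega$ that carries a positive-definite invariant bilinear form with $(\1|\1)=1$.
\end{description}
Such a VOA is simple. We work inside the real form, which we denote by $V$ again. Automorphisms are understood to preserve it. The next condition is imposed only where we say so.
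\begin{description}
\item{(II)}
$V_1=0$.
\end{description}

We write $Y(v,z)=\sum v_{(n)}z^{-n-1}$ and set $v_n=v_{(n+k-1)}$ for $v\in V_k$, so that $L_n=\omega_n$. A homogeneous vector $v$ is {\it quasi-primary}\/ if $L_1v=0$, and {\it primary}\/ if $L_nv=0$ for all $n>0$. If $v\in V_k$ is quasi-primary, then the adjoint of $v_n$ is $(-1)^kv_{-n}$. The quasi-primary vectors span the orthogonal complement of $L_{-1}V$. We use skew symmetry in the form
\begin{equation}
u_{(n)}v\equiv(-1)^{n+1}v_{(n)}u\pmod{L_{-1}V}.
\label{skew}
\end{equation}

For each $j$, fix an orthonormal basis $\W_j$ of the space of primary vectors of degree $j$, with $\W_0=\{\1\}$. Let $M(w)$ be the Virasoro submodule generated by $w$. By positivity we have an orthogonal decomposition
\begin{equation}
V=\bigoplus_{j\ge0}\ \bigoplus_{w\in\W_j}M(w).
\label{decomp}
\end{equation}

\subsection{Ranks less than one}

For $a,b\in V_2$ set $a\cdot b=a_{(1)}b$. Under (II) this product makes $B=V_2$ a commutative algebra with an invariant form and with the unity $\omega/2$. A nonzero $e\in B$ with $e\cdot e=2e$ is called an idempotent. It generates a unitary Virasoro action of central charge $2(e|e)$, and this central charge is at least $1/2$ by \cite{FQS}. In particular $c\ge1/2$.

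\begin{lemma}\label{small}
Suppose that $V$ satisfies {\rm (I)} and {\rm (II)}. If $\dim B\ge2$, then $c\ge1$.
\end{lemma}
\begin{proof}
Following \cite{MN}, let $x$ maximize $(x\cdot x|x)$ on the unit sphere of $B$. Then $x\cdot x=mx$ with $m>0$, so $e=2x/m$ is an idempotent. Take a unit vector $a\perp\omega$. The value of the cubic form at $(\cos t)\,\omega/\|\omega\|+(\sin t)\,a$ is $2\|\omega\|^{-1}(1+\frac32t^2)+O(t^3)$. Hence the maximum is not attained at $\omega/\|\omega\|$, and $e\ne\omega$. Now $e$ and $\omega-e$ are orthogonal idempotents, and their central charges add up to $c$.
\end{proof}

\subsection{A relation among the norms}

Let us say that a subspace $R\subset V_2$ is {\it admissible}\/ if it consists of primary vectors and $a_{(2)}b=0$ for all $a,b\in R$. Under (II), the orthogonal complement $P$ of $\omega$ in $B$ is admissible. For $a,b$ in an admissible subspace, skew symmetry gives $a\cdot b=b\cdot a$.

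Fix an admissible $R$. For a quasi-primary vector $v$ of even degree, define a symmetric operator $T_v$ on $R$ by
\begin{equation}
(a|T_vb)=(a|v_0b)\qquad(a,b\in R).
\end{equation}
Thus $T_\1=\id_R$.

Let $\varphi$ be any symmetric operator on $R$. Choose an orthonormal basis $\{a^i\}$ with $\varphi a^i=\varphi_ia^i$, and define the {\it Casimir vectors}\/ of $\varphi$ by
\begin{equation}
\kappa_n=\sum_i\varphi_i\,a^i_{(3-n)}a^i=\sum_i\varphi_i\,a^i_{2-n}a^i\ \in V_n.
\end{equation}

\begin{lemma}\label{casimir}
Let $v\in V_k$.
\begin{enumerate}[\rm(1)]
\item
For $m\ge1$ we have $(\kappa_{k+m}|L_{-m}v)=(k+2m-2)(\kappa_k|v)$.
\item
If $v$ is quasi-primary, then $(\kappa_k|v)=\tr(\varphi T_v)$ for even $k$, and $(\kappa_k|v)=0$ for odd $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $a\in R$ we have $[L_m,a_n]=(m-n)a_{m+n}$ and $L_ma=0$. Hence $L_m\kappa_n=(n+m-2)\kappa_{n-m}$, which is (1).

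If $k$ is odd, then $a_{(3-k)}a\in L_{-1}V$ by (\ref{skew}), so this vector is orthogonal to $v$. If $k$ is even, then
\[
(a_{(3-k)}a|v)=(a|a_{(k-1)}v)=(a|v_{(k-1)}a)=(a|T_va),
\]
where the second equality uses (\ref{skew}) and $L_1a=0$.
\end{proof}

\begin{prop}\label{relation}
Set $X=\sum_{i,l}\varphi_i\varphi_l\|a^i\cdot a^l\|^2$. Then
\begin{gather}
\|\kappa_4\|^2-\|\kappa_2\|^2=X+2\tr\varphi^2,\label{rel4}\\
\|\kappa_6\|^2-3\|\kappa_4\|^2+2\|\kappa_2\|^2=4\tr\varphi^2.\label{rel6}
\end{gather}
\end{prop}
\begin{proof}
Let $a,b\in R$ and $m\ge0$. Since $a_{(2)}b=0$ and $a_{(3)}b=(a|b)\1$, the commutator formula reads
\[
[a_m,b_{-m}]=(a_{(0)}b)_{(2)}+(m+1)(a\cdot b)_{(1)}+\binom{m+1}{3}(a|b).
\]
Set $\alpha=(a|(a_{(0)}b)_{(2)}b)$, $x=\|a\cdot b\|^2$ and $s=(a|b)^2$. By (\ref{skew}) we have $(a|(a\cdot b)_{(1)}b)=(a|b_{(1)}(a\cdot b))=x$. Therefore
\[
(a_{-m}a|b_{-m}b)=\alpha+(m+1)x+\binom{m+1}{3}s+(b_ma|a_mb).
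\]
For $m=0,2,4$ the last term is $x$, $s$, $0$ respectively. So the left-hand side takes the values
\[
\alpha+2x,\qquad\alpha+3x+2s,\qquad\alpha+5x+10s.
\]
Put $a=a^i$ and $b=a^l$, multiply by $\varphi_i\varphi_l$ and sum over $i,l$. The three sums are $\|\kappa_2\|^2$, $\|\kappa_4\|^2$ and $\|\kappa_6\|^2$, and the sum of the terms $s$ is $\tr\varphi^2$. Both identities follow.
\end{proof}

The point of (\ref{rel6}) is that the unknown multiplication of $B$ does not appear on its right-hand side.

\begin{note}
For $\varphi=\id$, the Casimir vectors and the recursion in Lemma \ref{casimir} are those of \cite{Ma1} and \cite{Tu}. Proposition \ref{relation} is an instance of the fact that a four-point function in a VOA is determined by finitely many coefficients (see e.g.\ \cite{HMPZ}).
\end{note}

\section{Gram Matrices}

We will evaluate the left-hand side of (\ref{rel6}) on each summand of (\ref{decomp}). In spite of the minus sign, every summand turns out to contribute nonnegatively. Throughout this section we assume $1\le c\le24$.

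\subsection{Quasi-primary components}

Let $\kappa_n'$ be the orthogonal projection of $\kappa_n$ to the space of quasi-primary vectors. It vanishes for odd $n$ by Lemma \ref{casimir}.

\begin{lemma}\label{quasi}
We have $\kappa_2=\kappa_2'$, $\ \|\kappa_4\|^2=\frac9{10}\|\kappa_2'\|^2+\|\kappa_4'\|^2$ and
\begin{equation}
4\tr\varphi^2=\frac1{70}\|\kappa_2'\|^2-\frac29\|\kappa_4'\|^2+\|\kappa_6'\|^2.
\label{relq}
\end{equation}
\end{lemma}
\begin{proof}
Write $(k)_r=k(k+1)\cdots(k+r-1)$. For a quasi-primary $q$ of degree $k>0$ we have $\|L_{-1}^rq\|^2=r!\,(2k)_r\|q\|^2$. Lemma \ref{casimir} gives $(\kappa_{k+r}|L_{-1}^rq)=(k)_r(\kappa_k|q)$. As $L_{-1}\1=0$, it follows that for $n>0$
\[
\|\kappa_n\|^2=\sum_{k+r=n,\ k>0}\frac{(k)_r^2}{r!\,(2k)_r}\,\|\kappa_k'\|^2 .
\]
This gives the first two assertions and $\|\kappa_6\|^2=\frac57\|\kappa_2'\|^2+\frac{25}9\|\kappa_4'\|^2+\|\kappa_6'\|^2$. Now substitute into (\ref{rel6}).
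\end{proof}

Let $w\in\W_j$. Assign a number $f$ to each monomial $L_{-m_1}\cdots L_{-m_r}w$ by the rule
\begin{equation}
f(w)=1,\qquad f(L_{-m}v)=(\deg v+2m-2)f(v),
\label{f}
\end{equation}
and extend it linearly to combinations of monomials. Then $(\kappa_n|v)=f(v)(\kappa_j|w)$ for every such combination $v$ of degree $n$. In particular, the Casimir vectors are orthogonal to $M(w)$ when $j$ is odd.

Suppose that $j$ is even. Take a basis of the quasi-primary vectors of degree $n$ in $M(w)$. Let $G$ be its Gram matrix and let $\mathbf f$ be the column of the values of $f$ on it. Then the component of $\kappa_n'$ in $M(w)$ has the squared norm
\begin{equation}
S_j(n)\,\bigl(\tr\varphi T_w\bigr)^2,\qquad\text{where }\ S_j(n)={}^t\mathbf f\,G^{-1}\mathbf f.
\label{S}
\end{equation}
Clearly $S_j(j)=1$, and $S_j(n)=0$ for $n<j$.

\subsection{Computation in the Virasoro modules}
\label{computation}

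We compute the remaining $S_j(n)$ for $n=2,4,6$. The quasi-primary subspace of $M(w)$ is isomorphic to $M(w)/L_{-1}M(w)$, which is spanned by the ordered monomials not involving $L_{-1}$. For $j>0$, its dimension is therefore at most $1$ in degree $j+2$ and at most $2$ in degree $j+4$. For $j=0$, the dimensions in the degrees $2,4,6$ are at most $1,1,2$, because $L_{-4}\1$, $L_{-6}\1$ and $(2L_{-4}L_{-2}+L_{-3}^2)\1$ lie in $L_{-1}M(\1)$.

The vectors listed below are annihilated by $L_1$, and their Gram determinants do not vanish for $c\ge1$. Hence they form bases.

\subsubsection*{Highest weight $4$}

For $q=(L_{-2}-\frac16L_{-1}^2)w$ we have $f(q)=8/3$ and $\|q\|^2=(c+24)/2$. Hence
\begin{equation}
S_4(6)=\frac{128}{9(c+24)}.
\end{equation}

\subsubsection*{Highest weight $2$}

For $q=(L_{-2}-\frac3{10}L_{-1}^2)w$ we have $f(q)=11/5$ and $\|q\|^2=(5c+44)/10$. In degree $6$ we take
\begin{align*}
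q_1&=\bigl(L_{-4}-\tfrac12L_{-1}L_{-3}+\tfrac19L_{-1}^2L_{-2}-\tfrac1{84}L_{-1}^4\bigr)w,\\
q_2&=\bigl(L_{-2}^2+\tfrac35L_{-4}-\tfrac13L_{-1}^2L_{-2}+\tfrac1{28}L_{-1}^4\bigr)w.
\end{align*}
These are orthogonal to $L_{-1}V$, so the inner products in Table \ref{table1} suffice to give
\[
\mathbf f=\begin{pmatrix}\frac{29}{63}\\[3pt]\frac{674}{105}\end{pmatrix},\qquad
G=\begin{pmatrix}\frac{70c+58}{63}&\frac{280c+1348}{105}\\[3pt]
\frac{280c+1348}{105}&\frac{c^2}2+\frac{87c}5+\frac{17788}{175}\end{pmatrix}.
\]
The determinant is $(5c+44)(c+15)(35c-34)/315$, and we obtain
\begin{equation}
S_2(4)=\frac{242}{5(5c+44)},\qquad
S_2(6)=\frac{4205c^2+1337966c-650760}{126(5c+44)(c+15)(35c-34)}.
\label{S2}
\end{equation}

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|c||c|c|c|c|c|}
\hline
&$L_{-4}w$&$L_{-2}^2w$&$L_{-1}L_{-3}w$&$L_{-1}^2L_{-2}w$&$L_{-1}^4w$\\
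\hline\hline
$f$&$8$&$24$&$30$&$80$&$120$\\
\hline\hline
$L_{-4}w$&$5c+16$&$3c+48$&$10c+60$&$10c+160$&$240$\\
\hline
$L_{-2}^2w$&$3c+48$&$\frac{(c+16)(c+24)}2$&$6c+156$&$18c+504$&$1152$\\
\hline
\end{tabular}
\caption{Values of $f$ and inner products for $w\in\W_2$}
\label{table1}
\end{table}

\subsubsection*{The vacuum module}

We have $f(\omega)=2$ and $\|\omega\|^2=c/2$. For $\Lambda=(L_{-2}^2-\frac35L_{-4})\1$ we have $f(\Lambda)=22/5$ and $\|\Lambda\|^2=c(5c+22)/10$. In degree $6$ we take
\[
q_1=\bigl(L_{-3}^2-\tfrac85L_{-4}L_{-2}-\tfrac47L_{-6}\bigr)\1,\qquad
q_2=\bigl(L_{-2}^3-\tfrac95L_{-4}L_{-2}-\tfrac67L_{-6}\bigr)\1 .
\]
Table \ref{table2} gives
\begin{equation}
\mathbf f=\frac1{35}\begin{pmatrix}-116\\372\end{pmatrix},\qquad
G=c\begin{pmatrix}\frac{36(70c+29)}{175}&-\frac{3348}{175}\\[3pt]
-\frac{3348}{175}&\frac{3c^2}4+\frac{99c}{10}+\frac{3966}{175}\end{pmatrix}.
\label{vacG}
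\end{equation}
The determinant is $\frac{27}{175}c^2(2c-1)(5c+22)(7c+68)$, and we obtain
\begin{equation}
\begin{gathered}
S_0(2)=\frac8c,\qquad S_0(4)=\frac{968}{5c(5c+22)},\\
S_0(6)=\frac{4(841c^2+177162c-43384)}{63c(2c-1)(5c+22)(7c+68)}.
\end{gathered}
\label{S0}
\end{equation}

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|c||c|c|c|c|}
\hline
&$L_{-6}\1$&$L_{-4}L_{-2}\1$&$L_{-3}^2\1$&$L_{-2}^3\1$\\
\hline\hline
$f$&$10$&$16$&$28$&$48$\\
\hline\hline
$L_{-6}\1$&$\frac{35c}2$&$5c$&$18c$&$24c$\\
\hline
$L_{-4}L_{-2}\1$&$5c$&$\frac{c(5c+16)}2$&$14c$&$\frac{c(9c+48)}2$\\
\hline
$L_{-3}^2\1$&$18c$&$14c$&$c(8c+36)$&$30c$\\
\hline
$L_{-2}^3\1$&$24c$&$\frac{c(9c+48)}2$&$30c$&$\frac{3c(c+8)(c+16)}4$\\
\hline
\end{tabular}
\caption{Values of $f$ and inner products in the vacuum module}
\label{table2}
\end{table}

\subsection{The Gram matrix of the zero modes}

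In view of (\ref{relq}), define numbers $d_j=d_j(c)$ by
\[
\frac4{d_j}=\frac1{70}S_j(2)-\frac29S_j(4)+S_j(6)\qquad(j=0,2,4,6).
\]
Inserting the values found above, we get
\begin{equation}
\begin{aligned}
d_0&=\frac{(2c-1)(5c+22)(7c+68)}{2(c^2-55c+748)},&\qquad d_4&=\frac{18(c+24)}{40-c},\\
d_2&=\frac{8(5c+44)(c+15)(35c-34)}{c\,(5c^2-572c+11220)},&d_6&=4.
\end{aligned}
\label{d}
\end{equation}
The two quadratic polynomials in the denominators decrease on $[0,24]$ and take the values $4$ and $372$ at $c=24$. Hence {\it all the $d_j$ are positive}\/ for $1\le c\le24$.

Let $\W=\W_0\cup\W_2\cup\W_4\cup\W_6$, and write $d_w=d_j$ for $w\in\W_j$. We have arrived at the following result.

\begin{theorem}\label{gram}
Let $V$ satisfy {\rm (I)} with $1\le c\le24$, and let $R$ be admissible. Then every symmetric operator $\varphi$ on $R$ satisfies
\begin{equation}
\tr\varphi^2=\sum_{w\in\W}\frac{(\tr\varphi T_w)^2}{d_w}.
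\label{parseval}
\end{equation}
Consequently, the Gram matrix
\[
\Gamma=\left(\frac{\tr T_wT_{w'}}{\sqrt{d_wd_{w'}}}\right)_{w,w'\in\W}
\]
has no eigenvalues other than $0$ and $1$.
\end{theorem}
\begin{proof}
The identity is the combination of (\ref{decomp}), (\ref{relq}) and (\ref{S}). It says that the map $A:\varphi\mapsto(d_w^{-1/2}\tr\varphi T_w)_{w\in\W}$ is an isometric embedding for the trace form. Hence $\Gamma=A\,{}^t\!A$ is an orthogonal projection.
\end{proof}

\begin{note}
The positivity of the $d_j$ plays the part that the positivity of the Gegenbauer coefficients plays in \cite{DGS}, \cite{OS} and \cite{Le}. In physics, four-point functions of currents in a chiral algebra were used in a similar spirit in \cite{BL}, to bound the central charges of four-dimensional theories.
\end{note}

\section{Determination of the Kissing Numbers}

We will read off the bound from Theorem \ref{gram} and compare it with known VOAs.

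\subsection{The upper bound}

Let $p=\dim R$. Taking $\varphi=\id_R$ in (\ref{parseval}), we find
\begin{equation}
p\left(1-\frac p{d_0}\right)=\sum_{w\in\W,\ w\ne\1}\frac{(\tr T_w)^2}{d_w}\ \ge\ 0.
\label{defect}
\end{equation}
Let us call $R$ {\it tight}\/ if $p=d_0$.

\begin{prop}\label{bound}
Let $V$ satisfy {\rm (I)} with $1\le c\le24$, and let $R\ne0$ be admissible. Then $\dim R\le d_0(c)$. Equality holds if and only if the Casimir vectors $\kappa_0,\ldots,\kappa_6$ of $\id_R$ belong to $M(\1)$. In that case their expressions in Virasoro monomials depend only on $c$.
\end{prop}
\begin{proof}
By (\ref{defect}) we have $p\le d_0$. Equality holds exactly when $(\kappa_j|w)=0$ for all $w\in\W_j$ with $1\le j\le6$. By Lemma \ref{casimir}, this means that $\kappa_0,\ldots,\kappa_6$ are orthogonal to all the $M(w)$ with $w\ne\1$. They are then determined by the equations $(\kappa_n|v)=d_0f(v)$ for the monomials $v\in M(\1)$.
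\end{proof}

\begin{note}
The condition $\kappa_n\in M(\1)$ for $n\le6$ is the hypothesis from which $(*)$ is derived in \cite{Tu}. It holds for VOAs of class $\mathcal S^6$. Identity (\ref{defect}) shows that in general the defect in $(*)$ is a sum of squares.
\end{note}

\subsection{Optimal VOAs}

Let $L$ be an even positive-definite lattice of rank $n$ with no roots and with $N$ vectors of norm $4$. The VOA $V_L^+$ has rank $n$ and satisfies (I) and (II), and its Griess algebra has dimension $n(n+1)/2+N/2$ (\cite{FLM}, \cite{DL}). We have $N=240$ for $\sqrt2E_8$ and $N=4320$ for the Barnes--Wall lattice $BW_{16}$.

The moonshine module satisfies (I) and (II) with a real form preserved by the Monster (\cite{FLM}, \cite{Mi}). The commutant $VB^\natural_0$ of an idempotent of central charge $1/2$ in this real form inherits both conditions. It has rank $47/2$, and the Baby Monster acts on its Griess algebra with constituents of degree $1$ and $96255$ (\cite{Ho1}).

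These examples are listed in Table \ref{table3}.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|c||c|c|c|}
\hline
$V$&$c$&$\dim B$&$d_0(c)$\\
\hline\hline
$V^+_{\sqrt2E_8}$&$8$&$156$&$155$\\
\hline
$V^+_{BW_{16}}$&$16$&$2296$&$2295$\\
\hline
$VB^\natural_0$&$47/2$&$96256$&$96255$\\
\hline
$V^\natural$&$24$&$196884$&$196883$\\
\hline
\end{tabular}
\caption{VOAs attaining the bound}
\label{table3}
\end{table}

Now let $V$ be any VOA satisfying (I) and (II) with $c\le24$. If $c\ge1$, then Proposition \ref{bound} for $R=P$ gives $\dim B\le1+d_0(c)$. If $1/2\le c<1$, the same inequality holds by Lemma \ref{small}, since $d_0(c)\ge0$. The function $d_0$ is strictly increasing on $[1/2,24]$, because its numerator increases and its denominator decreases. This completes the proof of our main result.

\begin{theorem}\label{main}
The Griess algebra $B$ of a VOA of rank $c\le24$ satisfying {\rm (I)} and {\rm (II)} obeys
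\[
\dim B\le\frac{c\,(70c^2+955c+2388)}{2\,(c^2-55c+748)}.
\]
In particular $\dim B\le196884$, with strict inequality if $c<24$. The kissing numbers in the ranks $8$, $16$, $47/2$ and $24$ are $156$, $2296$, $96256$ and $196884$ respectively.
\end{theorem}

\begin{remark}
Applied to $V_L^+$ with $n=8,16,24$, the theorem gives $N\le240$, $4320$, $196560$. Thus it contains the classical bounds in dimensions $8$ and $24$ for the special case of even lattices of minimum norm $4$.
\end{remark}

\subsection{The case of equality in rank $24$}

For an optimal VOA of rank $24$, the whole character is determined. Let $J=q^{-1}+196884q+\cdots$ be the character of $V^\natural$. The differential equation in the following proof is due to Tuite \cite{Tu}.

\begin{corollary}\label{character}
Let $V$ satisfy {\rm (I)} and {\rm (II)}. If $c\le24$ and $\dim V_2\ge196884$, then $c=24$ and $\dim V_n=\dim V_n^\natural$ for all $n$.
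\end{corollary}
\begin{proof}
By Theorem \ref{main} we have $c=24$, and $P$ is tight. So the Casimir vectors $\kappa_0,\kappa_2,\kappa_6$ of $\id_P$ are combinations of Virasoro monomials with coefficients independent of $V$. By (\ref{vacG}), the coefficient of $L_{-2}^3\1$ in $\kappa_6$ is a nonzero multiple of
\[
372\cdot36(70c+29)-116\cdot3348=13392\cdot70c\ne0.
\]

Transport these vectors to Zhu's isomorphic VOA structure $Y[\ ,\ ]$ on $V$. Let $Z(v)=\tr_V o(v)q^{L_0-1}$, where $o(v)$ is the zero mode. We use two consequences of Zhu's recursion formulas \cite{Zh}, which are identities of formal series and need no finiteness condition. First, $Z(a[-3]b)$ is a linear combination, with universal coefficients, of the series $E_{2k}Z(a[2k-3]b)$ for $k\ge2$. Here $E_{2k}$ is the Eisenstein series with constant term $1$. So $Z(\kappa_6)$ is a universal combination of $E_4Z(\kappa_2)$ and $E_6Z(\kappa_0)$. Second, for a Virasoro descendant $v$ of $\1$ of degree $2k$, the series $Z(v)$ is obtained from $Z(\1)$ by a universal modular differential operator of weight $2k$. Its term of order $k$ comes from $L[-2]^k\1$ alone.

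With $\theta=q\,d/dq$, it follows that $Z=Z(\1)$ satisfies
\[
\bigl(\theta-\tfrac13E_2\bigr)\bigl(\theta-\tfrac16E_2\bigr)\theta Z+\beta E_4\,\theta Z+\gamma E_6Z=0,
\]
where $\beta$ and $\gamma$ do not depend on $V$. In particular $J$ is a solution. The coefficients of $q^{-1}$ and $q^0$ then give $\gamma-\beta=14/9$ and $240\beta+504\gamma=32/3$. So $\beta=-290/279$ and $\gamma=16/31$. The indicial polynomial is $(x+1)(x^2-\frac32x+\frac{16}{31})$, whose only integral root is $-1$. Hence $J$ is the only solution of the form $q^{-1}+\sum_{n\ge0}z_nq^n$.
\end{proof}

\section{Actions of the Monster and the Baby Monster}

We will determine the least rank of a VOA on which either of these groups acts nontrivially in degree $2$. Condition (II) is not assumed in this section.

\subsection{Admissible subspaces from a group action}
\label{group}

We use the following facts about characters (see \cite{At} and \cite{Gr}). The smallest nontrivial degrees of the Monster are $196883$ and $21296876$. The module of degree $196883$ is unique and real, and its invariant cubic form is unique up to a scalar. The smallest nontrivial degrees of the Baby Monster are $4371$, $96255$ and $1139374$. The first two belong to unique real modules, and the symmetric square of the first has constituents of degree $1$, $96255$ and $9458750$.

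We also recall a standard construction. Let $u^1,\ldots,u^r$ be commuting orthonormal vectors in the Lie algebra $V_1$. Then $e=-\frac12\sum_iu^i_{-1}u^i$ is the conformal vector of the Heisenberg subalgebra that they generate. Its Virasoro operators $L^e_n$ agree with $L_n$ on this subalgebra for $n\ge-1$. Hence $(e|\omega)=(e|e)=r/2$, and the Cauchy--Schwarz inequality gives $r\le c$.

\begin{lemma}\label{constituent}
Let $V$ satisfy {\rm (I)} with $c\le24$. Let $H$ be the Monster or the Baby Monster, acting on $V$ by automorphisms and nontrivially on $V_2$. Then $c\ge1$, and $H$ acts trivially on $V_1$. Every nontrivial irreducible submodule $R\subset V_2$ is absolutely irreducible and admissible.
\end{lemma}
\begin{proof}
If $V_1\ne0$, then $c\ge1$ by the construction above. Otherwise Lemma \ref{small} applies. The compact Lie algebra $V_1$ has rank at most $24$, so its dimension is at most $24\cdot49<4371$. Hence $H$ acts trivially on it. The operators $L_1$ and $L_2$ map $R$ equivariantly to trivial modules, so $R$ consists of primary vectors.

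By skew symmetry, $a_{(2)}b$ is an alternating invariant map $R\times R\to V_1$. Each of its coordinates has the form $(a|\delta b)$, where $\delta$ is a skew-symmetric element of the division algebra $D=\mathrm{End}_H(R)$. Choose a $D$-basis $\{a^i\}$ of $R$ such that the subspaces $Da^i$ are mutually orthogonal. The real span of this basis is then admissible.

Let $\chi$ be an irreducible complex constituent of $R$. The span has dimension $\chi(1)$ or $\chi(1)/2$, so Proposition \ref{bound} gives $\chi(1)\le2\cdot196883$. All modules of such a degree are real. Thus $D=\RR$, and the span is $R$ itself.
\end{proof}

\subsection{The Monster}

We need the following theorem of Dong, Griess and Lam \cite{DGL}. Suppose that a simple VOA $V=\CC\1\oplus V_2\oplus\cdots$ has rank $24$, that its Griess algebra is isomorphic to that of $V^\natural$, and that $\dim V_n\le\dim V_n^\natural$ for $n\ge3$. Then $V\simeq V^\natural$.

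\begin{theorem}\label{monster}
Let $V$ be a VOA of rank $c\le24$ satisfying {\rm (I)}. If the Monster acts on $V$ by automorphisms and nontrivially on $V_2$, then $V$ is isomorphic over $\CC$ to the moonshine module.
\end{theorem}
\begin{proof}
Let $U$ be the sum of the nontrivial irreducible submodules of $V_2$. By Lemma \ref{constituent} and Proposition \ref{bound}, we have $c=24$, and every irreducible $R\subset U$ is tight of dimension $p=196883$.

We first show that $V_1=0$. Suppose that $u\in V_1$ is a unit vector, and let $e=-\frac12u_{-1}u$. The modes of $u$ commute with the Monster. Hence $u_nU=0$ for $n>0$, and $u_0$ is a skew-symmetric operator on $U$. Choose $R$ inside an eigenspace of $u_0^2$. Then $R$ consists of highest weight vectors of a single weight $h$ for the operators $L_n^e$. The vectors $e$ and $\Lambda^e=((L^e_{-2})^2-\frac35L^e_{-4})\1$ are quasi-primary in $V$, and their zero modes act on $R$ by $h$ and $h^2+h/5$.

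Since $R$ is tight, the Casimir vectors of $\id_R$ satisfy
\[
\kappa_2=\frac{2p}{\|\omega\|^2}\,\omega=\frac p6\,\omega,\qquad
\kappa_4'=\frac{22p}{5\|\Lambda\|^2}\,\Lambda=\frac{11p}{852}\,\Lambda .
\]
We have $(\omega|e)=1/2$ and $(\Lambda|\Lambda^e)=\|\Lambda^e\|^2=27/10$. Lemma \ref{casimir} now gives $h=1/12$ and $h^2+h/5=99/2840$. But $h=1/12$ implies $h^2+h/5=17/720$, a contradiction.

Thus (II) holds, and $P=R$ by Theorem \ref{main}. Identify $P$ with the corresponding subspace of $V^\natural$ by an equivariant isometry. The two cubic forms $(a\cdot b|b')$ on $P$ are invariant, hence proportional. For $\varphi=\id_P$, the number $X$ of Proposition \ref{relation} equals $8p/c$ plus the squared norm of the cubic form. By (\ref{rel4}) and tightness, $X$ is the same for $V$ and $V^\natural$. So the cubic forms agree up to a sign, which we remove by negating the isometry if necessary.

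Sending $\omega$ to $\omega$, we obtain an isomorphism of the Griess algebras. The graded dimensions agree by Corollary \ref{character}, and the theorem of \cite{DGL} applies.
\end{proof}

\subsection{The Baby Monster}

\begin{prop}
Let $V$ satisfy {\rm (I)}. If the Baby Monster acts on $V$ by automorphisms and nontrivially on $V_2$, then $c\ge47/2$. This rank is attained by $VB_0^\natural$.
\end{prop}
\begin{proof}
Suppose $c<47/2$, so that $d_0(c)<96255$. By Lemma \ref{constituent} and Proposition \ref{bound}, every nontrivial irreducible submodule $R\subset V_2$ has dimension $p=4371$. Fix such an $R$ and take $\varphi=\id_R$. The symmetric square of $R$ has no constituent of degree $4371$. Hence $a\cdot b=(a|b)\kappa_2/p$ for $a,b\in R$, and $X=\|\kappa_2\|^2/p$.

By (\ref{S2}) and (\ref{S0}), we have $S_j(4)\ge S_j(2)/6$ for $j=0,2$. Hence $\|\kappa_4'\|^2\ge\|\kappa_2\|^2/6$. Lemma \ref{quasi} and (\ref{rel4}) then yield
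\[
\frac{\|\kappa_2\|^2}{15}\le\|\kappa_4\|^2-\|\kappa_2\|^2=\frac{\|\kappa_2\|^2}p+2p .
\]
Since $\|\kappa_2\|^2\ge8p^2/c\ge p^2/3$, this forces $p\le105$, a contradiction.
\end{proof}

\section{Further Results and Questions}

\subsection{Norton's trace formula as an inequality}

Let $R_a$ denote the multiplication by $a$ on $B$. For the moonshine module, equality holds in the next proposition by Norton's formula (\cite{No}, \cite{Ma1}).

\begin{prop}
Let $V$ be a VOA of rank $24$ satisfying {\rm (I)} and {\rm (II)}. Then every real $a\in B$ satisfies
\[
\tr R_a^2\le4620\,(a|a)+5084\,(a|\omega)^2 .
\]
\end{prop}
\begin{proof}
Write $a=w+t\omega$ with $w\in P$. Decomposing $R_a$ into blocks for $B=P\oplus\RR\omega$, we get
\[
\tr R_a^2=\tr(T_w+2tT_\1)^2+\tfrac23(w|w)+4t^2 .
\]
The eigenvalues of $\Gamma$ are at most $1$, so the first term is at most $d_2(w|w)+4d_0t^2$. For $c=24$ we have $d_2=13858/3$ and $d_0=196883$. Hence $\tr R_a^2\le4620(w|w)+787536t^2$, which is the asserted bound.
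\end{proof}

\subsection{Superalgebras}
\label{super}

Let $V$ be a unitary vertex operator superalgebra over $\CC$ with $V_0=\CC\1$ and $V_{1/2}=V_1=0$. Then $V_{3/2}$ consists of primary vectors. It has an orthonormal basis $x^1,\ldots,x^p$ such that $x^i_r$ is adjoint to $x^i_{-r}$ for the Hermitian form $\langle\ |\ \rangle$.

\begin{prop}
If $0<c<49/2$, then
\[
\dim V_{3/2}\le\frac{8c(5c+22)}{3(49-2c)}.
\]
\end{prop}
\begin{proof}
Set $\kappa_n=\sum_ix^i_{3/2-n}x^i$. For basis vectors $x,y$, the anticommutator formula gives
\[
\langle x_{-r}x|y_{-r}y\rangle=\alpha+\binom{r+1/2}{2}\langle x|y\rangle^2-\langle y_rx|x_ry\rangle,
\]
where $\alpha$ is independent of $r$. The last term vanishes for $r=1/2$ and $r=5/2$. Hence $\|\kappa_4\|^2-\|\kappa_2\|^2=3p$.

Skew symmetry again gives $\kappa_3\in L_{-1}V$, and the rule (\ref{f}) becomes $f(L_{-m}v)=(\deg v+\frac32(m-1))f(v)$. As in Lemma \ref{quasi}, we get $3p=\|\kappa_4'\|^2-\frac1{10}\|\kappa_2'\|^2$. The values of $f$ on $\omega$, on $\Lambda$, and on the vector $q$ of degree $4$ in a module of highest weight $2$ are now $3/2$, $51/20$ and $17/10$. With the norms of Sect.\ \ref{computation}, we obtain
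\[
3p=\frac{9(49-2c)}{8c(5c+22)}\,p^2+\frac{49-c}{2(5c+44)}\sum_{w\in\W_2}|\langle\kappa_2|w\rangle|^2+\sum_{w\in\W_4}|\langle\kappa_4|w\rangle|^2 .
\]
The last two terms are nonnegative, and the bound follows.
\end{proof}

For $c=47/2$ the bound is $4371$. It is attained by the shorter moonshine module of H\"ohn \cite{Ho1}, which is unitary (\cite{CGH}).

\begin{note}
The corresponding equality under design conditions is studied in \cite{TV} and \cite{Ya}.
\end{note}

\subsection{Remaining questions}

We expect that each VOA in Table \ref{table3} is the only optimal one of its rank. For the present state of the uniqueness problem for $V^\natural$, see \cite{CC}.

The denominator of $d_0$ changes sign at $c=(55-\sqrt{33})/2=24.62\ldots$, and our argument gives no bound beyond this point. In fact the inequality of Theorem \ref{main} fails in rank $32$: its right-hand side is $139504$, whereas the Griess algebra of $V^\natural\otimes V^+_{\sqrt2E_8}$ has dimension $197040$.

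Finally, the author does not know whether $\dim V_2\le196884$ holds for $c\le24$ without (II), nor whether the hypothesis on $V_2$ in Theorem \ref{monster} can be replaced by faithfulness of the action on $V$.

\end{document}
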